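\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\ee}{\mathsf e}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\hi}{\hat\imath}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

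\title{Random Tilings and Gaussian Multiplicative Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the dimer model on a periodic bipartite planar graph in its liquid phase, for instance uniformly random domino or lozenge tilings of the plane. We prove that the normalized exponential of the height function converges to Gaussian multiplicative chaos throughout the subcritical phase. We also prove that the maximum of the centered height function on a disk of radius $N$, measured from its average, is $\frac{\sqrt2}{\pi}(\log N-\frac38\log\log N)$ up to a tight error. The main tool is a two-dimensional, multiscale Fisher--Hartwig estimate for Kasteleyn operators, valid for arbitrarily large real exponents.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

The height function of a random tiling is one of the basic discrete models whose scaling limit is the Gaussian free field \cite{Ken,KOS,BLR}. The free field has a rich geometry carried by its exceptionally high points. Its exponential defines a Gaussian multiplicative chaos, the area measure of Liouville quantum gravity, and its maximum has a universal expansion with a $\log\log$ correction. Convergence as a generalized function says little about these objects. They depend on events of polynomially small probability, and on every scale down to the lattice spacing, where the height function is integer valued and Lipschitz.

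For characteristic polynomials of random Hermitian matrices, convergence to multiplicative chaos was proved in the $L^2$-phase by Berestycki, Webb and Wong \cite{BWW}. They asked when the exponential of an approximately Gaussian log-correlated field converges to a chaos measure, and suggested that the phenomenon should extend beyond random matrices. We establish it for dimers, and we locate the maximum.

Let $h$ be the centered height function of a liquid dimer measure on a periodic bipartite planar graph; see Section~\ref{sec:prelim} for the definitions. This class contains every ergodic Gibbs measure whose slope is a non-integer interior point of the Newton polygon. In particular it contains the measures of every non-frozen slope for lozenges and for dominoes. Let $\bar h_N$ be a smooth average of $h$ at scale $N$, and put
\[
X(x)=\sqrt2\,\pi\,\big(h(x)-\bar h_N\big).
\]

\begin{theorem}\label{th:gmc}
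For every liquid dimer measure and every $\gamma\in(-2,2)$, the random measure
\[
\frac{e^{\gamma X(Nz)}}{\E e^{\gamma X(Nz)}}\,dz
\]
on the unit disk $\D$ converges in law as $N\to\infty$, for the weak topology, to the Gaussian multiplicative chaos $e^{\gamma\Gamma(z)-\frac{\gamma^2}2\E\Gamma(z)^2}dz$. Here $\Gamma$ is the Gaussian free field with covariance $\log\frac1{|z-w|}+\mathrm{const}$ on $\D$. The convergence holds jointly with that of $X(N\,\cdot)$ to $\Gamma$.
\end{theorem}

The interval $(-2,2)$ is the whole subcritical phase.

\begin{theorem}\label{th:max}
For every liquid dimer measure there are $C,c>0$ such that, for all $N\ge3$ and $y\ge0$,
\[
\P\Big(\Big|\max_{|x|\le N}X(x)-\big(2\log N-\tfrac34\log\log N\big)\Big|>y\Big)\le Ce^{-cy}.
\]
The same holds for $-X$. In particular,
\[
\max_{|x|\le N}h(x)-\min_{|x|\le N}h(x)-\frac{2\sqrt2}{\pi}\Big(\log N-\frac38\log\log N\Big)
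\]
is tight.
\end{theorem}

The two coefficients depend neither on the graph, nor on the weights, nor on the slope.

\subsection{Motivations and related results}

In random matrix theory the programme to which \cite{BWW} belongs is well advanced. Convergence to chaos is known in the subcritical phase for several one-dimensional ensembles \cite{LOS,CFLW,LN}. Two-dimensional chaos arises from matrix dynamics \cite{BF} and from non-Hermitian matrices \cite{CL}. For the circular $\beta$-ensemble one has Fisher--Hartwig asymptotics \cite{CMNN}, and tightness and convergence of the maximum \cite{CMN,PZ}. The leading order of the maximum was found for Wigner matrices in \cite{BLZ} and for the planar Coulomb gas in \cite{LLZ}.

For random surfaces, the precise results on extremes that we know concern real-valued fields: the discrete free field \cite{BDZ}, Ginzburg--Landau fields \cite{BW} and the sine-Gordon field \cite{BH}. For integer-valued surfaces in a rough phase there are bounds on the order of the maximum; see \cite{CMT} for lozenge tilings and \cite{Wir} for the integer-valued free field. We are not aware of an earlier proof of either theorem for such a surface.

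As in \cite{BWW}, exponential moments are determinants, which we evaluate by integrating a differential identity. Along a single line of the hexagonal lattice they are Toeplitz determinants with jump singularities. In two dimensions this structure is lost, and we invert a perturbed Kasteleyn operator directly. The closest earlier work is that of Dub\'edat \cite{Dub}, who found the asymptotics of correlations with imaginary exponents on isoradial graphs; see also Pinson \cite{Pin}. From \cite{Dub} we take the idea of treating a perturbed Kasteleyn operator as a Cauchy--Riemann operator with a potential, and of reading the variation of the determinant from its inverse near the diagonal. We need large real exponents, general periodic graphs, and perturbations acting on all scales at once. The resulting estimate, Proposition~\ref{prop:loc}, is a multiscale form of mod-Gaussian convergence \cite{JKN}.

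Given this estimate, Theorem~\ref{th:gmc} follows by the truncation method of \cite{Ber,LOS}. Theorem~\ref{th:max} follows Bramson's scheme \cite{Bra,BDZ,CMN}, with two further ingredients. The first is a deconvolution argument which turns Proposition~\ref{prop:loc} into ballot estimates, without any Markov structure across scales. The second is an approximate log-concavity of the law of the maximum, in the spirit of \cite{She}. We obtain it from the discrete Pr\'ekopa--Leindler inequality of \cite{KL}.

We do not prove convergence in law of the maximum. We also do not treat the critical value $\gamma=2$, or tilings of bounded domains.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} describes the model and states the main estimates. Section~\ref{sec:det} expresses exponential moments as determinants and gives the differential identity. Section~\ref{sec:inv} inverts the perturbed Kasteleyn operator, and Section~\ref{sec:int} integrates the identity. The two theorems are proved in Sections~\ref{sec:gmc} and~\ref{sec:max}. Routine computations for the unperturbed measure are in Appendix~\ref{app}.

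\section{Preliminaries and outline of the proof}\label{sec:prelim}

Constants may always depend on the dimer measure. We write $\br x=1+|x|$.

\subsection{Liquid dimer measures}

Let $\mathcal G$ be a connected, locally finite bipartite graph embedded in the plane with bounded faces and with positive edge weights. We assume that the graph, its colouring and its weights are invariant under a lattice $\LL$. Its vertices are grouped into cells indexed by $\LL$, each with $q$ white and $q$ black vertices. An edge is a pair $(x,\ee)$, where $x$ is the cell of its white end and $\ee$ ranges over a finite set of types. Its black end lies in the cell $x+s_\ee$.

After a periodic choice of real Kasteleyn signs, the Kasteleyn operator and its symbol are
\[
(KF)(x)=\sum_\ee K_\ee F(x+s_\ee)\quad(F:\LL\to\C^q),\qquad \widehat K(\xi)=\sum_\ee K_\ee e^{i\xi\cdot s_\ee}.
\]
The only non-zero entry of the $q\times q$ matrix $K_\ee$ is the signed weight of the edge.

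\begin{definition}\label{def:liquid}
The weights are \emph{liquid} if $\det\widehat K$ has exactly two zeros $p$ and $-p\neq p$ on the dual torus, and its differential at $p$ is an invertible map $\R^2\to\C$.
\end{definition}

Let $G(x,y)=G(x-y)$ be the kernel of the Fourier multiplier $\widehat K^{-1}$. The associated \emph{liquid dimer measure} is the law $\P$ of a random perfect matching such that, for distinct edges $w_ib_i$,
\begin{equation}\label{eq:kenyon}
\P(w_1b_1,\dots,w_rb_r\text{ are present})=\prod_{i}K(w_i,b_i)\,\det\big(G(b_i,w_j)\big)_{i,j\le r}.
\end{equation}

We use the following facts from \cite[Theorem 2.1 and Sections 4--5]{KOS}, which rely in part on \cite{She}. Formula \eqref{eq:kenyon} defines an ergodic Gibbs measure. It is the local limit of dimer measures on large tori, conditioned on a suitable homology class of the matching. Every ergodic Gibbs measure whose slope is a non-integer interior point of the Newton polygon has this form, after the weights are multiplied by $e^{B\cdot s_\ee}$ for some $B\in\R^2$.

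The matrix $\widehat K(p)$ has corank one. Choose non-zero vectors with $\mathbf u^{T}\widehat K(p)=0$ and $\widehat K(p)\mathbf v=0$, and put
\[
\omega_\ee=e^{ip\cdot s_\ee}\,\mathbf u^TK_\ee\mathbf v .
\]
The complex vector $\sum_\ee\omega_\ee s_\ee$ is proportional to the gradient of $\det\widehat K$ at $p$, so its real and imaginary parts are independent. We apply a linear map to the plane and rescale $\mathbf u$ so that $\LL$ has covolume one and
\begin{equation}\label{eq:dbar}
\sum_\ee\omega_\ee\,s_\ee\cdot\nabla=\partial_1+i\partial_2 .
\end{equation}
The plane is now identified with $\C$. Disks and distances, including those in the two theorems, refer to these coordinates.

\subsection{The height function and its averages}

Let $\eta_{x,\ee}$ be the indicator of the edge $(x,\ee)$ minus its expectation. The centered height function $h$ is defined on faces up to an additive constant. It changes by $\eta_{x,\ee}$ when one crosses $(x,\ee)$ with the white end on the left.

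Fix one face, and for $x\in\LL$ write $h(x)$ for the height of its translate by $x$. Extend $h$ to $\C$ as a function that is constant on the translates of a fundamental parallelogram. The other faces near $x$ have height $h(x)+O(1)$, so this convention does not affect Theorem~\ref{th:max}. Put $\phi=\sqrt2\pi h$.

Let $\chi_++\chi_-=1$ be a smooth partition of unity on the dual torus, with $\chi_\pm=1$ near $\pm p$. Write $G=G_++G_-$, where $G_\pm$ has multiplier $\chi_\pm\widehat K^{-1}$. The next lemma is a slightly sharpened form of computations in \cite[Section 4]{KOS}. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{le:kernel}
As $x\to\infty$ in $\LL$,
\begin{equation}\label{eq:Gasy}
G_+(x)=e^{ip\cdot x}\frac{\mathbf v\mathbf u^T}{2\pi x}+O(|x|^{-2}),
\end{equation}
and $G_-$ has the complex conjugate expansion. There is a constant $c_0$ such that, for all $x\ne y$ in $\C$,
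\begin{equation}\label{eq:var}
\tfrac12\E(\phi(x)-\phi(y))^2=\log|x-y|+c_0+O(|x-y|^{-1}).
\end{equation}
\end{lemma}

Fix a smooth radial probability density $\varrho$ supported in $\{1<|z|<2\}$. Let $R_k=r_0e^k$, where $r_0$ is large compared with the size of a cell, and define $n$ by $R_{n-1}<N\le R_n$. Set $D_N=\{|x|\le N\}$ and
\[
\bar\phi_N=\int\phi(Ny)\varrho(y)\,dy,\qquad S_k(x)=\int\phi(x+R_ky)\varrho(y)\,dy\quad(k\ge0).
\]
Finally let $X_k=S_k-\bar\phi_N$ and $X_{-1}=X=\phi-\bar\phi_N$. Since $h$ has bounded increments, $|X-X_k|\le CR_k$.

By \eqref{eq:var}, for $x,y\in D_N$ and $-1\le k,l\le n$,
\begin{equation}\label{eq:cov}
\E X_k(x)X_l(y)=\log\frac{N}{|x-y|\vee R_k\vee R_l}+O(1).
\end{equation}
We need more precision for the increments $I_k=S_{k+1}-S_k$, $k\ge0$. The average of $\log|y-y'|$ over two concentric circles is the logarithm of the larger radius. Hence
\[
\iint\log|R_ky-R_ly'|\,\varrho(y)\varrho(y')\,dy\,dy'=\log R_{k\vee l}+c_1+\sigma^2\delta_{kl}
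\]
with constants $c_1$ and $\sigma^2>0$. If $\mathsf g_k$ are independent $\mathcal N(0,\sigma^2)$ variables, independent of $\phi$, then \eqref{eq:var} gives
\begin{equation}\label{eq:incr}
\E\big(I_k(x)+\mathsf g_{k+1}-\mathsf g_k\big)\big(I_l(x)+\mathsf g_{l+1}-\mathsf g_l\big)=\delta_{kl}+O(e^{-k\vee l}).
\end{equation}
By the mean value property we also have
\begin{equation}\label{eq:incr2}
\E I_k(x)I_l(y)=O(e^{-k\vee l})\qquad\text{if }|x-y|\ge5R_{(k\vee l)+1}.
\end{equation}

\subsection{Gaussian multiplicative chaos}

Let $\Gamma$ be the whole-plane free field with zero $\varrho$-average. Its covariance is
\[
\mathsf C(z,w)=-\iint\log|y-y'|\,(\delta_z-\varrho)(dy)\,(\delta_w-\varrho)(dy'),
\]
which equals $\log\frac1{|z-w|}+c_\varrho$ on $\D$. Let $\Gamma_\epsilon(z)=\int\Gamma(z+\epsilon y)\varrho(y)dy$. For $|\gamma|<2$, the measures $e^{\gamma\Gamma_\epsilon-\frac{\gamma^2}2\E\Gamma_\epsilon^2}dz$ on $\D$ converge weakly in probability, as $\epsilon\to0$, to a non-trivial measure $\mu_\gamma$; see \cite{Ber}. This is the limit in Theorem~\ref{th:gmc}.

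\subsection{Outline of the proof}

For a finitely supported complex function $a$ on edges, write $\eta(a)=\sum a(x,\ee)\eta_{x,\ee}$. Let $\cX\subset\C$ be a non-empty set of at most $m$ points.

\begin{definition}
The variable $\eta(a)$ is a \emph{statistic of level $k\ge0$ and size $\lambda$} around $\cX$ if each $a(\cdot,\ee)$ is the restriction of a $C^2$ function, supported within distance $100R_k$ of $\cX$, such that
\[
|\nabla^ja|\le\lambda R_k^{-1-j},\qquad j=0,1,2.
\]
A \emph{chain} of size $\lambda$ is a finite sum $Y=\sum_{k\ge0}Y_k$, where $Y_k=\eta(a_k)$ has level $k$ and size $\lambda$. We write $Y_{<k}=\sum_{l<k}Y_l$.
\end{definition}

Smooth averages of the height are of this form. Suppose that $f$ has integral zero, is supported within $20R_k$ of a point of $\cX$, and satisfies $|\nabla^jf|\le\lambda R_k^{-2-j}$ for $j\le2$. Then $f=\operatorname{div}U$, with $U$ supported within $30R_k$ of that point and $|\nabla^jU|\le C\lambda R_k^{-1-j}$. So $\int\phi f$ is a sum, over pairs of adjacent parallelograms, of the jump of $\phi$ times the flux of $U$ through their common side. Each jump is a fixed finite combination of the $\eta_{x,\ee}$. Hence $\int\phi f$ has level $k$ and size $O(\lambda)$.

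In particular, for $x\in\cX\cap D_N$, the variables $\phi(x)-S_0(x)$, $I_k(x)$ and $X_n(x)$ have bounded size and levels $0$, $k$ and $n$. Thus every $X_k(x)$, $-1\le k\le n$, is a chain of bounded size.

We measure the failure of Gaussianity by
\[
\Psi(Y)=\E\exp\big(Y-\tfrac12\E Y^2\big).
\]
Our main estimate says that $\Psi$ is bounded and only feels the lowest levels of a chain.

\begin{proposition}\label{prop:loc}
For each $m$ there is $\epsilon_0>0$ with the following property. For every $\lambda$ there is $C=C(m,\lambda)$ such that, for every chain $Y=\sum_k\eta(a_k)$ of size $\lambda$ in which each $\Im a_k$ has size $\epsilon_0$,
\[
|\Psi(Y)|\le C\qquad\text{and}\qquad|\Psi(Y)-\Psi(Y_{<k})|\le Ce^{-k/3}\quad(k\ge0).
\]
If $Y$ is real, then also $\Psi(Y)\ge1/C$.
\end{proposition}

The constants depend neither on the number of levels nor on the positions of the points, which may merge. For a real chain $\Lambda$ we write $\P_\Lambda$ for the probability measure with density $e^\Lambda/\E e^\Lambda$. We will often use the following consequence, valid for real chains $\Lambda,Y$ of bounded size:
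\begin{equation}\label{eq:gauss}
\E e^{\Lambda}\asymp e^{\frac12\E\Lambda^2},\qquad \E_\Lambda e^{Y}\asymp e^{\E\Lambda Y+\frac12\E Y^2}.
\end{equation}
A second consequence is a Fisher--Hartwig formula.

\begin{proposition}\label{prop:fh}
There is a function $C:\R\to(0,\infty)$ with the following property. Let $m\ge0$, let $z_1,\dots,z_m\in\D$ be distinct, let $\gamma_1,\dots,\gamma_m\in\R$, and let $f_N\to f$ in $C_c^\infty(\C;\R)$. Then, as $N\to\infty$,
\begin{multline*}
\E\Big[e^{\int X(Nz)f_N(z)dz}\prod_{j=1}^me^{\gamma_jX(Nz_j)}\Big]
=\prod_{j}C(\gamma_j)N^{\gamma_j^2/2}\prod_{i<j}e^{\gamma_i\gamma_j\mathsf C(z_i,z_j)}\\
\times\exp\Big(\sum_j\gamma_j\int\mathsf C(z_j,w)f(w)dw+\frac12\iint\mathsf C(z,w)f(z)f(w)\,dz\,dw\Big)(1+o(1)).
\end{multline*}
\end{proposition}

The idea behind Proposition~\ref{prop:loc} is the following. Tilting by $e^{\eta(a)}$ only changes the edge weights. Near the frequencies $\pm p$, the operator $K$ acts like $\bar\partial$ and $\partial$, and the change of weights can be undone by multiplying the two modes by opposite phases $e^{\pm i\theta}$. For real $a$ these factors have modulus one, however large $a$ is. This gives the inverse of the perturbed operator accurately enough to show that edge probabilities respond almost linearly to $a$. Linear response is the same as a quadratic log-Laplace transform.

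\section{Kasteleyn determinants and a differential identity}\label{sec:det}

For a finitely supported $a$, let $K_a$ be the operator obtained by multiplying the weight of each edge $(x,\ee)$ by $e^{a(x,\ee)}$. When $\E e^{\eta(a)}\ne0$, let $\E_a$ denote integration against the complex measure with density $e^{\eta(a)}/\E e^{\eta(a)}$.

\begin{lemma}\label{le:det}
Suppose that $K_aG_a=I$ for a kernel $G_a$ with $G_a(x,y)\to0$ as $x\to\infty$, for each $y$. Then $\E e^{\eta(a)}\neq0$, and \eqref{eq:kenyon} holds for $\E_a$ with $K_a,G_a$ in place of $K,G$.
\end{lemma}

\begin{proof}
Let $V=K_a-K$, which has finitely many non-zero entries. Expanding $e^{\eta(a)}$ as a polynomial in the edge indicators and using \eqref{eq:kenyon}, we see that $\E e^{\eta(a)}$ is a non-zero multiple of $\det(I+VG)$.

If $KF=0$ and $F\to0$ at infinity, then the Fourier transform of $F$ is supported on $\{\pm p\}$. So $F$ is an exponential polynomial, and it must vanish. Since $KG_a=I-VG_a$, it follows that $G_a=G(I-VG_a)$. Therefore $(I+VG)(I-VG_a)=I$. The determinant is thus non-zero, and $G_a=G(I+VG)^{-1}$.

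For a further finite perturbation $V'$ of the weights,
\[
\det\big(I+(V+V')G\big)=\det(I+V'G_a)\det(I+VG).
\]
Expanding in $V'$ gives the last claim.
\end{proof}

Differentiating the definition of $\Psi$ gives our differential identity:
\begin{equation}\label{eq:di}
\partial_\tau\log\Psi\big(\eta(a+\tau b)\big)=\sum_{x,\ee}b(x,\ee)\Big(\E_{a+\tau b}\,\eta_{x,\ee}-\E\big[\eta_{x,\ee}\,\eta(a+\tau b)\big]\Big).
\end{equation}
If $b$ has level $k$, then $\sum|b|$ is of order $R_k$. So we need the bracket to a precision better than $1/R_k$.

\section{Inverting the perturbed Kasteleyn operator}\label{sec:inv}

In this section $a=\sum_{k\ge L}a_k$ satisfies the assumptions of Proposition~\ref{prop:loc} and has no level below $L$. We take $L$ large depending on $m$ and $\lambda$. Constants depend on $m$ and $\lambda$ but not on $L$. Put
\[
d(x)=R_L+\dist(x,\cX),\qquad\delta=\tfrac1{100}.
\]
Summing over levels gives $|\nabla^ja|\le Cd^{-1-j}$ for $j\le2$.

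\subsection{A gauge transformation}

Define by convolution in the plane
\[
\psi_+=-\frac1{2\pi x}*\sum_\ee\omega_\ee a(\cdot,\ee),\qquad\psi_-=-\frac1{2\pi\bar x}*\sum_\ee\bar\omega_\ee a(\cdot,\ee),
\]
and put $b_\pm(x,\ee)=a(x,\ee)+s_\ee\cdot\nabla\psi_\pm(x)$. By \eqref{eq:dbar},
\begin{equation}\label{eq:transport}
\sum_\ee\omega_\ee b_+(x,\ee)=0,\qquad\sum_\ee\bar\omega_\ee b_-(x,\ee)=0.
\end{equation}
For $j\le2$, the contribution of $a_k$ to $\nabla^j\psi_\pm$ is at most $C_m\lambda R_k(R_k\vee d)^{-1-j}$. To see this, put the derivatives on $a_k$ within distance $200R_k$ of $\cX$, and on the convolution kernel elsewhere. Summing over $k$,
\begin{equation}\label{eq:psi}
|\nabla\psi_\pm|\le Cd^{-1},\qquad|\nabla^2\psi_\pm|\le Cd^{-2}.
\end{equation}

Write $\psi_\pm=g\pm i\theta$. The function $\theta$ is linear in $a$, and it is real when $a$ is real. So $\Im\theta$ is the function $\theta$ associated with $\Im a$. Level $k$ therefore contributes at most $C_m\epsilon_0\min(1,|x-y|/R_k)$ to $|\Im\theta(x)-\Im\theta(y)|$. We fix $\epsilon_0$, depending only on $m$, so that
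\begin{equation}\label{eq:phase}
\big|e^{\pm i(\theta(x)-\theta(y))}\big|\le C\br{x-y}^{\delta}.
\end{equation}

The function $g$ may be large, but it can be gauged away. Put $K'=e^{-g}K_ae^{g}$. Its weights are those of $K$ multiplied by
\[
e^{a(x,\ee)+g(x+s_\ee)-g(x)}=1+O(d(x)^{-1}).
\]

\subsection{The parametrix}

By \eqref{eq:transport}, the vector $\sum_\ee b_+(x,\ee)e^{ip\cdot s_\ee}K_\ee\mathbf v$ is annihilated by $\mathbf u^T$, so it lies in the range of $\widehat K(p)$. We can therefore choose a $q\times q$ matrix $A_+(x)$, depending linearly on $b_+(x,\cdot)$, such that
\begin{equation}\label{eq:corrector}
\sum_\ee e^{ip\cdot s_\ee}K_\ee\big(b_+(x,\ee)+A_+(x)\big)\mathbf v=0.
\end{equation}
Define $A_-$ in the same way at $-p$. Then $|A_\pm|\le Cd^{-1}$ and $|\nabla A_\pm|\le Cd^{-2}$. Our approximate inverse of $K'$ is
\[
\widetilde G(x,y)=\sum_\pm e^{\pm i(\theta(x)-\theta(y))}\big(I+A_\pm(x)\big)G_\pm(x-y).
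\]
Below, ``$\mathrm{lin}$'' denotes a quantity that depends $\C$-linearly on $a$.

\begin{lemma}\label{le:error}
We have $K'\widetilde G=I+\cE$, where
\begin{equation}\label{eq:E1}
|\cE(x,y)|\le C\big(d(x)^{-1}\br{x-y}^{-2+\delta}+d(x)^{-2}\br{x-y}^{-1+\delta}\big).
\end{equation}
If $|x-y|\le d(y)^{1/2}$, then $\cE(x,y)=\mathrm{lin}+O(d(y)^{-2}\br{x-y}^{-1})$. Moreover,
\begin{equation}\label{eq:E2}
\sum_x\br{x-y}^{\kappa}|\cE(x,y)|\le Cd(y)^{\kappa-1+2\delta},\qquad0\le\kappa\le\tfrac34 .
\end{equation}
\end{lemma}

\begin{proof}
By definition,
\[
K'\widetilde G(x,y)=\sum_\pm e^{\pm i(\theta(x)-\theta(y))}\sum_\ee K_\ee\,e^{a(x,\ee)+\psi_\pm(x+s_\ee)-\psi_\pm(x)}\big(I+A_\pm(x+s_\ee)\big)G_\pm(x+s_\ee-y).
\]
By Taylor's formula and \eqref{eq:psi}, the inner sum equals
\[
\check\chi_\pm(x-y)I+\mathcal L_\pm(x,y)+O\big(d(x)^{-2}\br{x-y}^{-1}\big).
\]
Here $\check\chi_\pm$ is the rapidly decaying kernel of the multiplier $\chi_\pm$, and
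\[
\mathcal L_\pm(x,y)=\sum_\ee K_\ee\big(b_\pm(x,\ee)+A_\pm(x)\big)G_\pm(x+s_\ee-y)
\]
is linear in $a$. Insert \eqref{eq:Gasy}. The leading term cancels by \eqref{eq:corrector}, so $|\mathcal L_\pm|\le Cd(x)^{-1}\br{x-y}^{-2}$.Since $\chi_++\chi_-=1$, we obtain
\[
\cE=\sum_\pm\Big[\big(e^{\pm i(\theta(x)-\theta(y))}-1\big)\check\chi_\pm I+e^{\pm i(\theta(x)-\theta(y))}\big(\mathcal L_\pm+O(d(x)^{-2}\br{x-y}^{-1})\big)\Big].
\]
The first factor is $O(\br{x-y}^{1+\delta}/d(x))$. This follows from \eqref{eq:psi} if $|x-y|\le d(x)/2$, and from \eqref{eq:phase} otherwise. This proves \eqref{eq:E1}. For $|x-y|\le d(y)^{1/2}$, expanding the exponentials gives the second claim, with linear part $\sum_\pm[\pm i(\theta(x)-\theta(y))\check\chi_\pm I+\mathcal L_\pm]$.

We turn to \eqref{eq:E2}. In the region $|x-y|\le d(y)/2$ we have $d(x)\asymp d(y)$, and \eqref{eq:E1} gives a contribution $O(d(y)^{\kappa-1+\delta})$. In any disk of radius $\rho\ge2$ we have $\sum d^{-1}\le C\rho$ and $\sum d^{-2}\le C\log\rho$. So a shell $|x-y|\asymp\rho\ge d(y)/2$ contributes $O(\rho^{\kappa-1+\delta}\log\rho)$. Summing over dyadic $\rho$ finishes the proof.
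\end{proof}

\subsection{The true inverse and linear response}

The norm $\|T\|=\sup_y\sum_x\br{x-y}^{3/4}|T(x,y)|$ is submultiplicative. By \eqref{eq:E2}, $\|\cE\|\le CR_L^{-1/5}\le\frac12$ for large $L$. Put $G'=\widetilde G(I+\cE)^{-1}$. Then $K'G'=I$ and $G'=\widetilde G-G'\cE$. Since $|\widetilde G(x,y)|\le C\br{x-y}^{-1+\delta}$, we get
\begin{equation}\label{eq:Gprime}
|G'(x,y)|\le C\br{x-y}^{-3/4},\qquad|G'(x,y)-\widetilde G(x,y)|\le Cd(y)^{-1+2\delta}.
\end{equation}
The second bound uses the first one and \eqref{eq:E2} with $\kappa=0$.

The function $g$ is bounded for each fixed $a$, so Lemma~\ref{le:det} applies to $G_a=e^gG'e^{-g}$. The factors $e^{\pm g}$ cancel in \eqref{eq:kenyon}. Thus $\E e^{\eta(a)}\ne0$, and $\E_a$ is given by \eqref{eq:kenyon} with $K',G'$ in place of $K,G$.

\begin{proposition}\label{prop:response}
For every edge $(x,\ee)$,
\[
\E_a\eta_{x,\ee}=\E[\eta_{x,\ee}\,\eta(a)]+O\big(d(x)^{-4/3}\big).
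\]
\end{proposition}

\begin{proof}
Write $d=d(x)$ and $x'=x+s_\ee$. The probability of the edge under $\E_a$ is
\begin{equation}\label{eq:edge}
e^{a(x,\ee)+g(x')-g(x)}\tr\big[K_\ee G'(x',x)\big],
\end{equation}
and the prefactor is $1+\mathrm{lin}+O(d^{-2})$. We have
\[
G'(x',x)=\widetilde G(x',x)-\sum_zG'(x',z)\cE(z,x),\qquad\widetilde G(x',x)=G(s_\ee)+\mathrm{lin}+O(d^{-2}).
\]
By \eqref{eq:Gprime} and \eqref{eq:E2}, the terms with $|z-x|>d^{1/2}$ sum to $O(d^{-3/8}d^{-1+2\delta})=O(d^{-4/3})$.

For $|z-x|\le d^{1/2}$ we have $\widetilde G(x',z)=G(x'-z)+O(d^{-1})$, and hence $G'(x',z)=G(x'-z)+O(d^{-1+2\delta})$. Replacing $G'$ by $G$ in these terms costs $O(d^{-2+4\delta})$. Replacing $\cE$ by its linear part then costs $O(d^{-2}\log d)$. So
\[
G'(x',x)=G(s_\ee)+\mathrm{lin}+O(d^{-4/3}),
\]
and also $G'(x',x)-G(s_\ee)=O(d^{-1+2\delta})$. By \eqref{eq:edge}, $\E_a\eta_{x,\ee}=\ell(a)+O(d^{-4/3})$ for some linear functional $\ell$.

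To identify $\ell$, apply this to $\tau a$ with complex $|\tau|\le\min(1,\epsilon_0/\lambda)$. These functions satisfy our assumptions. The map $\tau\mapsto\E_{\tau a}\eta_{x,\ee}-\tau\ell(a)$ is holomorphic and $O(d^{-4/3})$ on this disk. Cauchy's estimate for its derivative at $0$ gives $\E[\eta_{x,\ee}\eta(a)]=\ell(a)+O(d^{-4/3})$.
\end{proof}

\section{Integrating the differential identity}\label{sec:int}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Fix $L$ as in Section~\ref{sec:inv}. Constants may now depend on it. For $k\ge L$ let $a^{(k)}=\sum_{L\le l<k}a_l$, and let $H=e^{Y_{<L}}$. Then
\begin{equation}\label{eq:three}
\Psi(Y_{<k})=\Psi\big(\eta(a^{(k)})\big)\cdot\E_{a^{(k)}}H\cdot\exp\Big(-\tfrac12\E Y_{<L}^2-\E\big[Y_{<L}\,\eta(a^{(k)})\big]\Big).
\end{equation}
We estimate the change in each factor from $k$ to $k+1$. Section~\ref{sec:inv} applies to $a=a^{(k)}+\tau a_k$ for all $\tau\in[0,1]$.

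By \eqref{eq:di} and Proposition~\ref{prop:response}, the logarithm of the first factor changes by at most
\[
CR_k^{-1}\sum_{d(x)\le101R_k}d(x)^{-4/3}\le CR_k^{-1/3}.
\]

The variable $H$ is a linear combination, with boundedly many bounded coefficients, of indicators of sets of edges within $100R_L$ of $\cX$. So $\E_aH$ is bounded, by \eqref{eq:kenyon} and \eqref{eq:Gprime}. Consider the covariance under $\E_a$ of such an indicator with a distant edge $(x,\ee)$. It consists of the terms of the determinant in which that edge is not a fixed point of the permutation. Each such term has two factors of size $O(d(x)^{-3/4})$. Hence
\[
|\partial_\tau\E_aH|\le CR_k^{-1}\sum_{d(x)\le101R_k}d(x)^{-3/2}\le CR_k^{-1/2}.
\]

Finally, $|\E\eta_{x,\ee}\eta_{y,\ee'}|\le C\br{x-y}^{-2}$ by \eqref{eq:kenyon} and \eqref{eq:Gasy}. So the exponent in the third factor changes by $O(R_k^{-1}\log R_k)$.

Summing over $k$ shows that the three factors are bounded and that $|\Psi(Y)-\Psi(Y_{<k})|\le Ce^{-k/3}$ for $k\ge L$. For $k<L$ this follows from boundedness. If $Y$ is real, then $\E_a$ is a probability and $H\ge1/C$, so all three factors are bounded below.
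\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fh}]
Let $x_j\in\LL$ be the lattice point whose parallelogram contains $Nz_j$. The total exponent $Y$ is a real chain of bounded size around $\{0,x_1,\dots,x_m\}$. For fixed $k\ge1$ and large $N$, we have $Y_{<k}=\sum_j\gamma_j(\phi(x_j)-S_k(x_j))$.

The summands depend on boundedly many edges, and their mutual distances tend to infinity. They are therefore asymptotically independent, by \eqref{eq:kenyon}. So $\Psi(Y_{<k})\to\prod_j\Psi(\gamma_j(\phi(0)-S_k(0)))$. Letting $k\to\infty$, Proposition~\ref{prop:loc} gives
\[
\Psi(Y)\to\prod_j\Psi_\infty(\gamma_j),\qquad\text{where }\Psi_\infty(\gamma)=\lim_{k\to\infty}\Psi\big(\gamma(\phi(0)-S_k(0))\big)\in(0,\infty).
\]
By \eqref{eq:var}, $\E X(Nz)^2=\log N+c_0+c_\varrho+o(1)$ for $z\in\D$. All other covariances in $\E Y^2$ converge to those of $\Gamma$. The claim follows with $C(\gamma)=\Psi_\infty(\gamma)e^{\gamma^2(c_0+c_\varrho)/2}$.
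\end{proof}

\section{Proof of Theorem~\ref{th:gmc}}\label{sec:gmc}

All our estimates are symmetric under $\phi\to-\phi$, so we take $\gamma\in(0,2)$. It suffices to work along subsequences on which $R_n/N\to r\in[1,e]$. Put $W_k=e^{\gamma X_k}/\E e^{\gamma X_k}$.

Fix $j$. By Proposition~\ref{prop:fh} with $m=0$, the field $X_{n-j}(N\,\cdot)$ converges to $\Gamma_{re^{-j}}$ in finite-dimensional distributions, jointly with smooth averages of $X(N\,\cdot)$. Its derivatives have bounded variances, by \eqref{eq:var}, so the convergence holds in $C(\overline\D)$. The normalizing expectations converge uniformly, by Proposition~\ref{prop:loc}. Thus $W_{n-j}(Nz)dz$ converges in law to the regularized chaos at scale $re^{-j}$, which tends to $\mu_\gamma$ as $j\to\infty$. The theorem therefore reduces to the next statement.

\begin{proposition}
For every bounded measurable $f$ on $\D$,
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\E\Big|\int_\D f(z)\big(W_{-1}(Nz)-W_{n-j}(Nz)\big)dz\Big|=0.
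\]
\end{proposition}

\begin{proof}
Choose $\gamma'>\gamma$ such that $\kappa=\gamma\gamma'-\gamma^2/2<2$. Fix an integer $M\ge2$, let $j>M$, and for $k\in\{-1,n-j\}$ put
\[
\overline W_k(x)=W_k(x)\,\one\big\{X_l(x)\le\gamma'(n-l)\text{ for all }k\le l\le n-M\big\}.
\]

\emph{The truncation is harmless.} By \eqref{eq:gauss} and \eqref{eq:cov}, with $\epsilon=\gamma'-\gamma$,
\begin{equation}\label{eq:trunc}
\E\big[W_k(x)-\overline W_k(x)\big]\le\sum_{l=k}^{n-M}\E\big[W_k(x)e^{\epsilon(X_l(x)-\gamma'(n-l))}\big]\le C\sum_{i\ge M}e^{-\epsilon^2i/2}.
\end{equation}

\emph{A uniform bound.} Let $x=Nz$, $y=Nw$ and $k,k'\in\{-1,n-j\}$. Let $l$ be the least level in $[k,n-M]$ with $R_l\ge|x-y|$, or $l=n-M$ if there is none. Then
\[
\overline W_k(x)\le C\exp\Big(\gamma\big(X_k(x)-X_l(x)\big)+\gamma\gamma'(n-l)-\tfrac{\gamma^2}2(n-k)\Big).
\]
By \eqref{eq:cov}, $X_k(x)-X_l(x)$ has variance $l-k+O(1)$, and its covariance with $X_{k'}(y)$ is $O(1)$. So \eqref{eq:gauss} gives, uniformly in $N$ and $j$,
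\begin{equation}\label{eq:dom}
\E\,\overline W_k(x)\overline W_{k'}(y)\le Ce^{\kappa(n-l)}\le C_M|z-w|^{-\kappa}.
\end{equation}

\emph{The pointwise limit.} Fix $z\ne w$ and put $\Lambda=\gamma X_k(x)+\gamma X_{k'}(y)$. The left side of \eqref{eq:dom} is $\E[W_k(x)W_{k'}(y)]$ times the $\P_\Lambda$-probability of the two barrier events. We let $N\to\infty$ and then $j\to\infty$.

By Proposition~\ref{prop:fh}, the first factor tends to $e^{\gamma^2\mathsf C(z,w)}$. By the same proposition, for fixed $J$ the $\P_\Lambda$-law of $(X_{n-i}(x),X_{n-i}(y))_{M\le i\le J}$ converges. Its limit is the law of the corresponding averages of $\Gamma+\gamma\mathsf C(z,\cdot)+\gamma\mathsf C(w,\cdot)$, whose marginals have no atoms. As in \eqref{eq:trunc}, the $\P_\Lambda$-probability that a barrier fails at some level $n-i$ with $i>J$ is at most $C_{z,w}e^{-\epsilon^2J/2}$, uniformly in $N$ and $j$. Hence the left side of \eqref{eq:dom} has a limit, and the limit is the same for the four choices of $(k,k')$.

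Since $\kappa<2$, the bound \eqref{eq:dom} is integrable. Expanding the square and using dominated convergence,
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\E\Big(\int_\D f(z)\big(\overline W_{-1}(Nz)-\overline W_{n-j}(Nz)\big)dz\Big)^2=0.
\]
We conclude by \eqref{eq:trunc}, letting $M\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{th:max}}\label{sec:max}

\subsection{Ballot estimates}

Let $\alpha=9/20$. What matters is that $5/12<\alpha<1/2$. For a time horizon $T\ge1$, write $\hi=\min(i,T-i)$.

Let $\mathsf B$ be a random walk from $0$ with standard Gaussian steps. We use the classical barrier estimates; see \cite[Section 4]{BL} or the appendix of \cite{CMN}. For each $b>0$ there are $C,c,y_b>0$ such that, for all $T\ge1$ and $y\ge1$,
\begin{align}
\P\big(\mathsf B_i\le y+b\hi^\alpha\text{ for all }i\le T,\ \mathsf B_T\ge-y\big)&\le Cy^3T^{-3/2},\label{eq:bal1}\\
\P\big(\mathsf B_i\le y_b-b\hi^\alpha\text{ for all }i\le T,\ \mathsf B_T\ge-y_b\big)&\ge cT^{-3/2}.\label{eq:bal2}
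\end{align}

Let $\cJ=\{0=i_0<i_1<\dots<i_J=T\}$ be the set of $i\in[0,T]$ for which $\hi$ is a sixth power. The gap of $\cJ$ containing $i$ has length $O(1+\hi^{5/6})$. For $b\in\R$ put
\[
\cB(b,y)=\{z:\ z_i\le y+b\hi^\alpha\text{ for all }i\in\cJ,\ z_T\ge-y\}.
\]
The difference between $\mathsf B$ and its linear interpolation along $\cJ$ is independent of $\mathsf B|_\cJ$. Since $\alpha>5/12$, with probability at least $\frac12$ this difference is at most $C+\hi^\alpha$ for all $i$. So \eqref{eq:bal1} implies
\begin{equation}\label{eq:bal3}
\P\big(\mathsf B\in\cB(3,y)\big)\le Cy^3T^{-3/2}.
\end{equation}

We now transfer these bounds to the height function. Let $r\in\{1,2\}$ and $k_0\ge0$. Let $x_1,\dots,x_r$ be points, with $|x_1-x_2|\ge5R_{k_0+T}$ if $r=2$. Let $\Lambda$ be a real chain of size $\lambda$ around a set of at most two points containing them. For $0\le i\le T$ define the recentered walks
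\[
Z_i(x)=S_{k_0+i}(x)-S_{k_0}(x)-\E\big[\Lambda\,(S_{k_0+i}(x)-S_{k_0}(x))\big].
\]

\begin{proposition}\label{prop:ballot}
The following holds with constants depending only on $\lambda$.
\begin{enumerate}
\item[(a)] For $y\ge1$, $\ \P_\Lambda\big(Z(x_1),\dots,Z(x_r)\in\cB(1,y)\big)\le C\big(y^3T^{-3/2}\big)^r$.
\item[(b)] There are $L,y_1,c>0$ such that, if $k_0\ge L$,
\[
\P_\Lambda\big(Z_i(x_1)\le y_1-\tfrac12\hi^\alpha\text{ for all }i\le T,\ Z_T(x_1)\ge-y_1\big)\ge cT^{-3/2}.
\]
\end{enumerate}
\end{proposition}

Proposition~\ref{prop:loc} only controls characteristic functions at small frequencies, so we add noise that removes the others. Let $\mathsf N$ be a random variable with all moments finite, whose characteristic function is supported in $[-1,1]$. For $i\in\cJ\setminus\{0\}$ let $\mathsf n_i=w_i\mathsf N_i$, where the $\mathsf N_i$ are independent copies of $\mathsf N$ and $w_i=C_*(1+\hi)^{1/3}$. Note that $\sum_{i\in\cJ}1/w_i\le C/C_*$ uniformly in $T$. With $\mathsf g_i$ as in \eqref{eq:incr}, put
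\[
Z^*_i=Z_i+\mathsf g_i-\mathsf g_0+\mathsf n_i,\qquad i\in\cJ\setminus\{0\},
\]
and $Z_0^*=\mathsf n_0=0$. If $r=2$ we use independent noises for the two walks, and $\mathsf B$ denotes a pair of independent Gaussian walks.

\begin{lemma}\label{le:deconv}
Let $C_*$ be large enough. There is a complex measure $\nu$ on $\R^{rJ}$ such that
\[
\int(1+\|u\|_1)^6\,|\nu|(du)\le Ce^{-k_0/3},
\]
and such that, under $\P_\Lambda$, the increments of $Z^*$ along $\cJ$ have the law of the increments of $\mathsf B+\mathsf n$ convolved with $\delta_0+\nu$.
\end{lemma}

\begin{proof}
We describe the case $r=1$. For $r=2$ each variable below is doubled, and one also uses \eqref{eq:incr2}.

For complex $t=(t_l)_{0\le l<T}$, let $Y=\sum_lt_lI_{k_0+l}(x_1)$. By the definition of $\Psi$,
\[
\E_\Lambda e^{i(Y-\E\Lambda Y)}=\frac{\Psi(\Lambda+iY)}{\Psi(\Lambda)}e^{-\frac12\E Y^2}.
\]
By \eqref{eq:incr}, the increments of $(Z_i+\mathsf g_i-\mathsf g_0)_{i\le T}$ thus have characteristic function $e^{-\frac12\sum t_l^2}\Theta(t)$, where
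\[
\Theta(t)=\frac{\Psi(\Lambda+iY)}{\Psi(\Lambda)}\exp\Big(-\frac12\sum_{l,l'}\epsilon_{ll'}t_lt_{l'}\Big),\qquad\epsilon_{ll'}=O\big(e^{-k_0-l\vee l'}\big).
\]
This function is entire and $\Theta(0)=1$. By Proposition~\ref{prop:loc} there is $\epsilon_1>0$ such that, on the polydisk $\max_l|t_l|\le\epsilon_1$,
\begin{equation}\label{eq:Theta}
|\Theta(t)-\Theta(t')|\le Ce^{-(k_0+i)/3}\qquad\text{whenever }t_l=t'_l\text{ for all }l<i.
\end{equation}

Now take $t$ equal to a constant $\tau_j$ on each block $[i_{j-1},i_j)$. Telescoping gives $\Theta=1+\sum_{j\le J}\Delta_j$, where
\[
\Delta_j=\Theta(\tau_1,\dots,\tau_j,0,\dots,0)-\Theta(\tau_1,\dots,\tau_{j-1},0,\dots,0).
\]
By \eqref{eq:Theta}, $|\Delta_j|\le Ce^{-(k_0+i_{j-1})/3}$ on the polydisk. Let $\chi$ be a smooth cutoff equal to $1$ on $[-\epsilon_1/4,\epsilon_1/4]$ and supported in $[-\epsilon_1/2,\epsilon_1/2]$. By Cauchy's estimates, all derivatives of $\Delta_j\prod_{l\le j}\chi(\tau_l)$ of order at most $8$ in each variable are bounded by $C^je^{-(k_0+i_{j-1})/3}$.

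This function is therefore the Fourier transform of a measure $\nu_j$ on $\R^j$, with density at most
\[
C^je^{-(k_0+i_{j-1})/3}\prod_{l\le j}(1+|u_l|)^{-8}.
\]
Regard $\nu_j$ as a measure on $\R^J$ carried by the first $j$ coordinates, and put $\nu=\sum_j\nu_j$. Since $i_j\ge((j-1)/2)^6$ for $j\geq1$, the required moment bound follows.

Finally, the characteristic function of the increments of $\mathsf n$ vanishes unless $|\tau_j-\tau_{j+1}|\le1/w_{i_j}$ for all $j$, where $\tau_{J+1}=0$. For large $C_*$ this forces $|\tau_j|\le\epsilon_1/4$ for all $j$. There the cutoffs equal $1$, so the two measures in the statement have the same Fourier transform.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ballot}]
Let $\Xi$ be the maximum of $(|\mathsf n_i|+|\mathsf g_i|+|\mathsf g_0|-\hi^\alpha)_+$ over $i\in\cJ$ and over the $r$ walks. It is independent of $Z$ and $\mathsf B$. Since $\alpha>1/3$, all its moments are bounded uniformly in $T$. Choose a constant $y_*$ with $\P(\Xi\le y_*)\ge\frac12$.

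(a) The probability in question is at most $2\P_\Lambda(Z^*\in\cB(2,y+y_*))$. By Lemma~\ref{le:deconv}, this is at most
\[
2\int\P\big(\mathsf B\in\cB(3,y+y_*+\Xi+\|u\|_1)\big)\,|\delta_0+\nu|(du).
\]
Now apply \eqref{eq:bal3} to each of the $r$ walks.

(b) By \eqref{eq:bal2} with $b=3$, we have $\P(\mathsf B+\mathsf n\in\cB(-2,y'))\ge cT^{-3/2}$ for some constant $y'$. As in (a), the contribution of $\nu$ is $O(e^{-k_0/3}T^{-3/2})$. So for large $k_0$,
\[
\P_\Lambda\big(Z^*\in\cB(-2,y')\big)\ge\tfrac c2T^{-3/2}.
\]
On this event $Z\in\cB(-1,y'+\Xi)$. By (a), the part of the event on which $\Xi>y$ has probability at most $C\,\E[(y'+\Xi)^3\one_{\Xi>y}]\,T^{-3/2}$. Taking $y$ large, we find a constant $y_0$ such that
\begin{equation}\label{eq:skeleton}
\P_\Lambda\big(Z\in\cB(-1,y_0)\big)\ge\tfrac c4T^{-3/2}.
\end{equation}

It remains to treat the times $i\notin\cJ$. Let $i'$ be the preceding point of $\cJ$, and let $\Delta=i-i'\le C\hi^{5/6}$. Tilt further by $\Delta^{-1/2}(Z_i-Z_{i'})$. By \eqref{eq:gauss}, this tilt has bounded normalization. By \eqref{eq:incr}, it changes the centering of the walk by $O(\Delta^{1/2})$. So (a), applied to the new tilt, gives
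\[
\P_\Lambda\big(Z\in\cB(-1,y_0),\ Z_i-Z_{i'}>y+\tfrac14\hi^\alpha\big)\le C\hi^{5/4}\exp\big(-c\,\hi^{-5/12}(y+\hi^\alpha)\big)\,T^{-3/2}.
\]
Since $\alpha>5/12$, the sum over $i$ is less than half of the right side of \eqref{eq:skeleton} when $y$ is a large constant. Since $\min(i',T-i')^\alpha\ge\frac34\hi^\alpha-C$, this proves (b).
\end{proof}

For the rest of the section put $v_T=2-\frac{3\log T}{4T}$. We will use
\begin{equation}\label{eq:speed}
e^{-v_T^2T/2}\asymp e^{-2T}T^{3/2},\qquad e^{-v_T^2i/2}\le e^{-2i}T^{3i/(2T)}\le Ce^{-2i}i^{3/2}\quad(1\le i\le T).
\end{equation}
Let $\mathcal M=\max_{D_N}X$ and $\mathfrak m=nv_n$. Then $\mathfrak m=2\log N-\frac34\log\log N+O(1)$. Since $X$ is bounded when $N$ is bounded, we may assume that $n$ is large.

\subsection{The upper tail}

\begin{proposition}\label{prop:upper}
For $y\ge0$, $\ \P(\mathcal M>\mathfrak m+y)\le Ce^{-y}$.
\end{proposition}

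\begin{proof}
We first control oscillations. Let $Q$ be a square of side $2R_k$ centered at $x_0\in D_N$, and let
\[
O=\sup_{x\in Q}|S_k(x)-S_{k+1}(x_0)|.
\]
By the Sobolev embedding $W^{2,1}\subset L^\infty$, $O$ is at most a constant times the sum of the averages over $Q$ of $|S_k(x)-S_{k+1}(x_0)|$ and of $R_k^j|\nabla^jS_k(x)|$, $j=1,2$. By Jensen's inequality,
\begin{equation}\label{eq:osc}
e^{3O}\le2\int e^{Y_s}\,\pi(ds),
\end{equation}
where $\pi$ is a probability measure and each $Y_s$ is a real statistic of level $k$ and bounded size around $x_0$. By \eqref{eq:var}, $\E Y_s^2$ and $\E Y_sX_l(x_0)$, for $k<l\le n$, are bounded. The same argument at level $n$ gives
\begin{equation}\label{eq:top}
\P\big(\max_{D_N}|X_n|>y\big)\le Ce^{-y}.
\end{equation}

Let $y\ge1$ and $v=v_n$. Put
\[
\overline X_l=X_l-v(n-l),\qquad\hat l=\min(l,n-l),\qquad b_l=y+\hat l^\alpha .
\]
Suppose that $\max|X_n|\le y$ and $\max X_0>\mathfrak m+y$, the maxima being over $D_N$. Then there is a largest $k<n$ with $\max\overline X_k>b_k$. Cover $D_N$ by $Ce^{2(n-k)}$ squares $Q$ as above. Let $\mathcal C$ be the event that $\max|X_n|\le y$, that this largest level is $k$, and that $\overline X_k>b_k$ somewhere in a given $Q$.

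On $\mathcal C$, the variable $u=b_{k+1}-\overline X_{k+1}(x_0)$ satisfies $0\le u\le O+C$. Since $v\le2$,
\[
\one_{\mathcal C}\le Ce^{3O-3u}\one_{\mathcal C}\le Ce^{3O}\,e^{v(\overline X_{k+1}(x_0)-b_{k+1})}\,e^{-u}\,\one_{\mathcal C}.
\]
Put $\Lambda_s=Y_s+vX_{k+1}(x_0)$. By \eqref{eq:osc}, \eqref{eq:gauss} and \eqref{eq:cov},
\begin{equation}\label{eq:cell}
\P(\mathcal C)\le Ce^{-v^2(n-k)/2}\,e^{-vb_{k+1}}\sup_s\E_{\Lambda_s}\big[e^{-u}\one_{\mathcal C}\big].
\end{equation}

If $k\ge n/2$, we bound the last expectation by $1$. If $k<n/2$, consider the walk $Z=Z(x_0)$ with $k_0=k+1$ and $T=n-k-1$. By \eqref{eq:cov},
\[
Z_i=\overline X_{k+1+i}(x_0)-\overline X_{k+1}(x_0)+O(1).
\]
On $\mathcal C$ we have $Z_i\le b_{k+1+i}-b_{k+1}+u+C\le\hi^\alpha+u+C$ and $Z_T\ge-C(y+k)$. Split according to the integer part of $u$ and apply Proposition~\ref{prop:ballot}(a). This bounds the last expectation in \eqref{eq:cell} by $C(y+k)^3n^{-3/2}$.

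In both cases \eqref{eq:speed} gives
\[
\P(\mathcal C)\le Ce^{-2(n-k)}(y+\hat k)^3e^{-v(y+\hat k^\alpha)}.
\]
Sum over the squares and over $k$, using $v\ge3/2$. Together with \eqref{eq:top} and $|X-X_0|\le C$, this proves the proposition.
\end{proof}

\subsection{A lower bound with positive probability}

\begin{proposition}\label{prop:lower}
There are $C,c>0$ such that $\P(\mathcal M\ge\mathfrak m-C)\ge c$ for all large $N$.
\end{proposition}

\begin{proof}
Fix $L$ as in Proposition~\ref{prop:ballot}(b), for the tilts $v(S_L-S_n)(x)$ with $v\le2$. Put $T=n-L$ and $v=v_T$. For $x\in\LL\cap D_N$ define
\[
U_i(x)=S_{L+i}(x)-S_n(x)-v(T-i),\qquad0\le i\le T,
\]
and, for a large constant $y_2$,
\[
\cA(x)=\big\{U_i(x)\le y_2-\tfrac12\hi^\alpha\text{ for all }i,\ U_0(x)\ge-y_2\big\}.
\]

\emph{One point.} Take $\Lambda=v(S_L-S_n)(x)$ and $k_0=L$. Then $Z_i=U_i-U_0+O(1)$, and $U_T=0$. So Proposition~\ref{prop:ballot} gives $\P_\Lambda(\cA(x))\asymp T^{-3/2}$. On $\cA(x)$ we have $\Lambda=v^2T+O(1)$, while $\E e^\Lambda\asymp e^{v^2T/2}$. By \eqref{eq:speed},
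\begin{equation}\label{eq:first}
\P(\cA(x))\asymp e^{-2T}.
\end{equation}

\emph{Two points.} Suppose that $R_{L+i+2}\le|x-x'|<R_{L+i+3}$ with $i\ge1$. Then $i\le T-2$. We claim that
\begin{equation}\label{eq:second}
\P\big(\cA(x)\cap\cA(x')\big)\le Ce^{-2(T+i)}e^{-\hi^\alpha/4}.
\end{equation}
Take
\[
\Lambda=v\sum_{z\in\{x,x'\}}\Big[(S_L-S_{L+i})(z)+\tfrac12(S_{L+i}-S_n)(z)\Big].
\]
By \eqref{eq:cov}, $\E\Lambda^2=v^2(T+i)+O(1)$. Also $\E\Lambda X_k(z)=v(n-k)+O(1)$ for $z\in\{x,x'\}$ and $L\le k\le n$.

Put $u=y_2-\frac12(U_i(x)+U_i(x'))$. On $\cA(x)\cap\cA(x')$ we have $u\ge\frac12\hi^\alpha$ and $\Lambda=v^2(T+i)+vu+O(1)$. Moreover $|U_i(x)|$ and $|U_i(x')|$ are at most $2u+C$. Hence
\[
\P\big(\cA(x)\cap\cA(x')\big)\le Ce^{-v^2(T+i)/2}\,\E_\Lambda\big[e^{-vu}\one_{\cA(x)\cap\cA(x')}\big].
\]
We split according to the integer part of $u$ and apply Proposition~\ref{prop:ballot}(a) in one of two ways.

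If $i\le T/2$, we use the single walk around $x$ from level $L+i$ to level $n$. It lies in $\cB(1,2u+C)$, which gives a factor $C(1+u)^3T^{-3/2}$. In this case $e^{-v^2(T+i)/2}\le Ce^{-2(T+i)}T^{3/2}\hi^{3/2}$, by \eqref{eq:speed}.

If $i>T/2$, we use the two walks around $x$ and $x'$ from level $L$ to level $L+i$. This is allowed because $|x-x'|\ge5R_{L+i}$. Both lie in $\cB(1,2u+C)$, which gives a factor $C(1+u)^6T^{-3}$. In this case $e^{-v^2(T+i)/2}\le Ce^{-2(T+i)}T^{3}$.

Summing over $u\ge\frac12\hi^\alpha-1$ proves \eqref{eq:second} in both cases.

\emph{Conclusion.} Let $\mathcal N=\sum_{x\in\LL\cap D_N}\one_{\cA(x)}$. There are of order $e^{2T}$ terms, so $\E\mathcal N\ge c$ by \eqref{eq:first}. Given $x$, there are $O(e^{2i})$ points $x'$ as in \eqref{eq:second}. There are also $O(1)$ points with $|x-x'|<R_{L+3}$, for which we use \eqref{eq:first}. So $\E\mathcal N^2\le C$, and $\P(\mathcal N\ge1)\ge c$ by Cauchy--Schwarz.

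On $\cA(x)$ we have $X(x)\ge X_L(x)-C\ge\mathfrak m+X_n(x)-C$. We conclude with \eqref{eq:top}.
\end{proof}

\subsection{The lower tail}

We use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{KL}; see also \cite{HKS}. If $f_1,\dots,f_4:\Z^D\to[0,\infty)$ satisfy
\[
f_1(H)f_2(H')\le f_3\Big(\Big\lfloor\frac{H+H'}2\Big\rfloor\Big)f_4\Big(\Big\lceil\frac{H+H'}2\Big\rceil\Big)
\]
for all $H,H'$, with rounding taken coordinatewise, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

\begin{lemma}\label{le:logconcave}
The function $F(t)=\P(\mathcal M\le\mathfrak m+t)$ satisfies $F(s)F(t)\le F\big(\frac{s+t}2+5\big)^2$ for all real $s,t$.
\end{lemma}

\begin{proof}
The variable $\mathcal M$ is a function of finitely many edges. It therefore suffices to prove the inequality for the same function on a large torus, under the dimer measure conditioned on a homology class.

Fix a matching in this class. The matchings in the class correspond bijectively to integer functions $H$ on faces, vanishing at a base face, whose increment across each edge lies in a prescribed pair of consecutive integers. The weight of a matching is the exponential of an affine function of $H$.

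If $H$ and $H'$ are admissible, then so are $\lfloor(H+H')/2\rfloor$ and $\lceil(H+H')/2\rceil$. These two functions sum to $H+H'$, so the product of the two weights is unchanged. Moreover, $\mathcal M$ is a maximum of affine functions of $H$. Changing $H$ by at most $\frac12$ at every face changes $\mathcal M$ by at most $\sqrt2\pi<5$. So if $\mathcal M(H)\le\mathfrak m+s$ and $\mathcal M(H')\le\mathfrak m+t$, then both rounded midpoints have $\mathcal M\le\mathfrak m+\frac{s+t}2+5$. Now apply the inequality above to the weights multiplied by the indicators of these events.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:max}]
The upper tail is Proposition~\ref{prop:upper}. By that proposition and Proposition~\ref{prop:lower}, there are constants $t_0<t_1$ and $c>0$ such that $F(t_0)\le1-2c$ and $F(t_1)\ge1-c$ for all large $N$.

Put $\rho(u)=F(t_1-u)/F(t_1)$. This function is non-increasing, and $\rho(t_1-t_0)\le1-c$. Lemma~\ref{le:logconcave} gives $\rho(2u+10)\le\rho(u)^2$. Iterating,
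\[
\rho\big(2^j(t_1-t_0+10)-10\big)\le(1-c)^{2^j},\qquad j\ge0,
\]
which is the exponential bound on the lower tail.

The whole argument applies equally to $-X$. Adding the two statements and dividing by $\sqrt2\pi$ gives the last assertion.
\end{proof}

\appendix

\section{Asymptotics for the unperturbed measure}\label{app}

\begin{proof}[Proof of Lemma~\ref{le:kernel}]
The adjugate of $\widehat K(p)$ is a non-zero multiple of $\mathbf v\mathbf u^T$. By Cramer's rule and \eqref{eq:dbar}, for small $\xi$,
\[
\widehat K(p+\xi)^{-1}=\frac{\mathbf v\mathbf u^T}{i(\xi_1+i\xi_2)}+r(\xi),\qquad|\nabla^jr(\xi)|\le C_j|\xi|^{-j}.
\]
A dyadic decomposition and integration by parts show that $r$ contributes $O(|x|^{-2})$ to $G_+(x)$. The function $1/(i(\xi_1+i\xi_2))$ is the Fourier transform of $1/(2\pi x)$, the fundamental solution of $\partial_1+i\partial_2$. The smooth cutoff produces a rapidly decaying error. This proves \eqref{eq:Gasy}. The statement for $G_-$ follows from $\widehat K(-\xi)=\overline{\widehat K(\xi)}$.

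By \eqref{eq:kenyon}, for $x\ne0$,
\begin{align*}
\E\,\eta_{x,\ee}\eta_{0,\ee'}&=-\tr\big[K_\ee G(x+s_\ee)K_{\ee'}G(s_{\ee'}-x)\big]\\
&=\frac1{2\pi^2}\Re\frac{\omega_\ee\omega_{\ee'}}{x^2}+\frac{\Re(c_{\ee\ee'}e^{2ip\cdot x})}{|x|^2}+O(|x|^{-3})
\end{align*}
for some constants $c_{\ee\ee'}$.

Since $\mathbf u$ and $\mathbf v$ are null vectors, $\omega$ is a periodic divergence-free flow from white to black vertices. By \eqref{eq:dbar}, its homology class is $\sum_\ee\omega_\ee s_\ee=(1,i)$. Its flux across a dual path from a face to the translate of that face by $\ell\in\LL$ is therefore $\pm i\ell$, with a sign that does not depend on $\ell$.

Write $\nabla_\ell f(x)=f(x+\ell)-f(x)$, and let $D(x)=\frac12\E(\phi(x)-\phi(0))^2$ for $x\in\LL$. For $\ell,\ell'$ in a basis of $\LL$, summing the edge covariances along dual paths gives
\[
\nabla_\ell\nabla_{\ell'}D(x-\ell')=\E\,\nabla_\ell\phi(x)\nabla_{\ell'}\phi(0)=-\Re\frac{\ell\ell'}{x^2}+\frac{\Re(c_{\ell\ell'}e^{2ip\cdot x})}{|x|^2}+O(|x|^{-3}).
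\]
The first term on the right is the second derivative of $\log|x|$ in the directions $\ell,\ell'$. So the second differences of $\widetilde D=D-\log|\cdot|$ consist of an oscillating term of order $|x|^{-2}$ and an error $O(|x|^{-3})$.

In particular $\nabla_\ell\widetilde D$ has a limit at infinity, which is $0$ because $\widetilde D$ is even. Since $p\ne-p$, some basis vector $\ell'$ has $e^{2ip\cdot\ell'}\ne1$. Sum the second differences along the ray from $x$ in the direction $\pm\ell'$ that points away from the origin. Summation by parts gives $\nabla_\ell\widetilde D(x)=O(|x|^{-2})$. Hence $\widetilde D(x)=c_0+O(|x|^{-1})$.

This is \eqref{eq:var} on $\LL$. It extends to $\C$ because $\phi$ is piecewise constant and $|\log t|\le1/t$ for $t\le1$.
\end{proof}

\end{document}
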